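# Turán's theorem for sparse graphs: the optimal dependence on the clique number

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every $K_r$-free graph with $n$ vertices and average degree at most $d$ has an independent set of size at least $c\,\frac nd\cdot\frac{\log d}{\log r}$, where $c>0$ is absolute. This is best possible up to the constant for all $3\le r\le d$, and it answers a question of Bansal, Gupta and Guruganesh. We deduce a super-exponential improvement on the Erdős–Szekeres bound for $R(s,k)$ whenever $s=k^{o(1)}$. We also find induced bipartite subgraphs of minimum degree $\Omega(\log d/\log r)$ in $K_r$-free graphs of minimum degree $d$, and bound the integrality gap of the Lovász theta function by $\widetilde O(d/\log^2 d)$.

## 1. Introduction

Logarithms are natural. The constants $c,C$ and all implied constants are absolute.

By Turán's theorem, a graph with $n$ vertices and average degree $d$ has $\alpha(G)\ge n/(d+1)$. Ajtai, Erdős, Komlós and Szemerédi [1] asked how much is gained when $G$ is $K_r$-free. Kwan, Letzter, Sudakov and Tran [11] point to this Ramsey problem as closely tied to finding dense induced bipartite subgraphs. Up to constants, the known gains over $n/d$ are as follows.

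| Source | Gain |
|---|---|
| Ajtai, Komlós, Szemerédi [2] | $\log d$, for $r=3$ |
| Ajtai, Erdős, Komlós, Szemerédi [1] | $\log((\log d)/r)$ |
| Shearer [14] | $\log d/(r\log\log d)$ |
| Bansal, Gupta, Guruganesh [4] | $\sqrt{\log d/\log r}$ |
| OpenAI [13], proving the conjecture of [1] | $c_r\log d$, for fixed $r$ |
| Kang (see [6]); Davies, Dhawan, Methuku, Nguyen, Seo [6] | $(\log d)/r$ |

Alon [3] obtained the gain $\log d/\log r$ under the much stronger hypothesis that every neighbourhood is $r$-colourable. Bansal, Gupta and Guruganesh asked whether it holds for all $K_r$-free graphs, and showed that it would be optimal for $r\ge\log d$. We determine the order of magnitude in the whole range.

**Theorem 1.1.** *Let $r\ge3$ and $d\ge2$. Every $K_r$-free graph $G$ with $n$ vertices and average degree at most $d$ satisfies*
$$\alpha(G)\ge c\,\frac nd\cdot\frac{\log d}{\log r}.$$
*For all $3\le r\le d$, this is best possible up to the value of $c$.*

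**Corollary 1.2.** *For all $3\le s\le k$, the Ramsey number satisfies*
$$R(s,k)\le\Big(\frac{C\log s}{\log k}\Big)^{s-2}\binom{k+s-2}{s-1}.$$

The bound $R(s,k)\le k(Ck/\log k)^{s-2}$ of [2] improves on the Erdős–Szekeres bound $\binom{k+s-2}{s-1}$ only for $s=O(\log k)$. For larger $s$, the savings in [5, 9] are exponential in $s$. Our saving is super-exponential whenever $s=k^{o(1)}$.

**Corollary 1.3.** *Every $K_r$-free graph of minimum degree at least $d\ge2$ has an induced bipartite subgraph of minimum degree at least $c\log d/\log r$.*

The main theorem of [11] gives $c^r\log d/\log\log d$, and the work of Martinsson and Steiner [12] removes the $\log\log d$ for fixed $r$. By Corollary 1.3, every graph of minimum degree $d$ contains $K_t$ or an induced bipartite subgraph of minimum degree at least $t$, where $t=\Omega(\log d/\log\log d)$. Dense random graphs show that $t=O(\log d)$. This nearly determines the optimal function in a conjecture of Esperet, Kang and Thomassé [8].

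**Corollary 1.4.** *If $G$ has maximum degree at most $d$, with $d$ large, then*
$$\vartheta(G)/\alpha(G)=O\big(d\,(\log\log d/\log d)^2\big).$$

The bound in [4] has exponent $3/2$ in place of $2$.

**Method.** Random independent sets are a classical tool for this problem [14, 3, 7]. We use a random multiset in which edges are allowed, each at a cost $e^{-\beta}$. When $\beta=C\log r$, Jensen's inequality shows that the partition function is large. We then show that $\beta$ can be doubled if the activity is multiplied by $d^{O(\sqrt{(\log r)/\beta})}$. These exponents are summable, so we can continue until edges are rare.

To double $\beta$, we let two species of particles coexist and show that the more repulsive one takes over. This requires few edges between the species, which follows from a bound on weighted codegrees (Proposition 5.1).

Sections 3 and 4 prepare that bound. They are inspired by the cross-mass estimate and the random walks in neighbourhoods of [13], although the statements and proofs differ. The proof of Theorem 1.1 is self-contained apart from the classical Turán and Erdős–Szekeres bounds.

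## 2. The model

In Sections 2–5, $\Gamma$ is a finite $K_r$-free graph, and
$$q=\log r,\qquad \Lambda=20r,\qquad \beta\ge C_0q,$$
where $C_0$ is a sufficiently large absolute constant. Inequalities such as $\Lambda^{10}\le e^\beta$ are used without comment. We write $N(x_1,\dots,x_k)$ for the common neighbourhood, and $g(A)=\sum_{x\in A}g(x)$.

Each vertex $x$ has an *activity* $\lambda_x>0$. Each edge $xy$ has a *coupling* $\beta_{xy}\in[\beta,2\beta]$. Put $\beta_{xy}=0$ for all other pairs, including $x=y$.

A *configuration* $I$ is a finite multiset of vertices. Its elements are *particles*, and $I(x)$ is the multiplicity of $x$. We use the distribution
$$\mathbb P(I)=\frac1Z\prod_x\frac{\lambda_x^{I(x)}}{I(x)!}\,\exp\Big(-\sum_{xy\in E(\Gamma)}\beta_{xy}I(x)I(y)\Big).$$
Define $H_I(x)=\sum_y\beta_{xy}I(y)$ and $f_I(x)=\lambda_xe^{-H_I(x)}$. Then
$$e^{-2\beta}f_I\le f_{I+z}\le f_I.\tag{1}$$
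We have $(I(z)+1)\mathbb P(I+z)=f_I(z)\mathbb P(I)$. Iterating gives the standard *insertion identity* of Georgii, Nguyen and Zessin: for $\varphi\ge0$,
$$\mathbb E\sum_{\mathbf z\text{ in }I}\varphi(I-\mathbf z,\mathbf z)=\mathbb E\sum_{\mathbf z\in\Gamma^h}\varphi(I,\mathbf z)\prod_if_I(z_i)\prod_{i<i'}e^{-\beta_{z_iz_{i'}}}.\tag{2}$$
The sum on the left is over ordered $h$-tuples of distinct particles. In particular, $\mathbb E I(x)=\mathbb Ef_I(x)$.

For a nonnegative function of a configuration and $k$ vertices, write
$$\langle\varphi\rangle=\mathbb E\sum_{x_1,\dots,x_k}\varphi(I,x_1,\dots,x_k)\prod_if_I(x_i).$$
This defines a finite measure on tuples $(I,x_1,\dots,x_k)$, which we call *mass*. All densities below are with respect to mass. Let $M$ be the mass of ordered edges and $T$ the mass of ordered triangles. The weighted codegree is
$$\kappa_I(x_1,\dots,x_k)=f_I(N(x_1,\dots,x_k)).$$
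We omit the subscript $I$ when it is clear. A tuple of vertices is *independent* if no two entries are adjacent. Repetitions are allowed.

**Lemma 2.1.** *Let $g\ge0$ be a vertex weighting, $A\subseteq\Gamma$, $h\ge1$ and $\rho=\min(r^h,h^r)$. The independent tuples in $A^h$ have total product weight at least $h!\,(g(A)/\rho)^h$.*

*Proof.* Assume $g(A)>0$, and sample $\rho$ vertices of $A$ independently with probabilities proportional to $g$. Adjacency defines a $K_r$-free graph on the $\rho$ indices. As $\rho\ge\binom{r+h-2}{h-1}$, some $h$ samples are independent. So the first $h$ samples are independent with probability at least $1/\binom\rho h\ge h!/\rho^h$. ∎

## 3. Deleting particles

By (1), deleting $b$ particles could increase the weight of a set exponentially in $b$. We show that typically the weight stays polynomial in $b$, whichever particles are deleted. For $A\subseteq\Gamma$, put
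$$X_I(A)=\max_{B\subseteq I}\big(f_{I-B}(A)^{1/\Lambda}-|B|\big).$$
This is nonnegative, and by (1) it does not increase when a particle is added to $I$.

**Lemma 3.1.** *For every $A\subseteq\Gamma$, we have $\mathbb EX_I(A)\le\mathbb EI(A)+2e^\beta$.*

*Proof.* Let $Y$ be the same maximum, restricted to those $B$ that contain all particles in $A$. Then $X_I(A)\le Y+I(A)$. It suffices to prove $\mathbb E[Y\mathbf 1_{Y\ge e^\beta}]\le1$.

For a configuration $J$, define
$$s=f_J(A)^{1/\Lambda},\qquad g=\frac{f_J\mathbf 1_A}{f_J(A)},\qquad D=\{z\notin A:g(N(z))\ge1/s\},\qquad F=f_J(A\cup D).$$
Let $\mathcal J$ be the set of $J$ such that
$$J(A)=0,\qquad s\ge e^\beta,\qquad \sum_{z\in J}g(N(z))^2\le s.$$

*Step 1: the optimal deletion.* Suppose $Y\ge e^\beta$. Let $B$ attain $Y$ and put $J=I-B$, so that $s=Y+|B|$.

Let $z\in B$ lie outside $A$. Comparing $B$ with $B-z$ gives $s(1-g(N(z)))^{1/\Lambda}\le s-1$. Hence $z\in D$.

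Let $B'\subseteq J$. Comparing $B$ with $B+B'$ and using Jensen's inequality gives
$$s\exp\Big(\frac1\Lambda\sum_{z\in B'}g(N(z))\Big)\le f_{J-B'}(A)^{1/\Lambda}\le s+|B'|.$$
So the $i$th largest value of $g(N(z))$ over particles of $J$ is at most $\Lambda\log(1+i)/i$. The squares of these values sum to $O(\Lambda^2)\le s$, and therefore $J\in\mathcal J$.

For fixed $J\in\mathcal J$, sum $\mathbb P(J+B)$ over multisets $B$ on $A\cup D$ with $|B|\le s$. The result is at most $\mathbb P(J)\sum_{b\le s}F^b/b!\le eF^s\,\mathbb P(J)$. Also $Y\le s$ and $es\le F^s$.

Let $\mathcal J_m$ consist of the $J\in\mathcal J$ with $\lceil F^{1/\Lambda}\rceil=m$. For these, $m\ge s\ge e^\beta$. We obtain
$$\mathbb E[Y\mathbf 1_{Y\ge e^\beta}]\le\sum_{J\in\mathcal J}F^{2s}\,\mathbb P(J)\le\sum_{m\ge e^\beta}m^{2\Lambda m}\,\mathbb P(\mathcal J_m).\tag{3}$$

*Step 2: $\mathcal J_m$ is unlikely.* Put $h=6m$. Let $\mathcal J'$ consist of the $J\in\mathcal J_m$ with $f_J(A)\ge F/2$, and let $\mathcal J''=\mathcal J_m\setminus\mathcal J'$.

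Apply (2) to the insertion of an independent $h$-tuple from $A$ into a member of $\mathcal J'$. The resulting configuration has exactly $h$ particles in $A$, so the left side is at most $h!$. Lemma 2.1 gives
$$\mathbb P(\mathcal J')\le(2h^r/F)^h.$$

For $J\in\mathcal J''$, sample $v,v'$ independently from $g$. The variable $f_J(D\cap N(v,v'))$ is at most $F$ and has mean at least $F/(2m^2)$. The variable $J(N(v,v'))$ has mean at most $m$. So with probability at least $1/(4m^2)-1/(8m^2)$,
$$f_J(D\cap N(v,v'))\ge\frac F{4m^2}\qquad\text{and}\qquad J(N(v,v'))\le8m^3.$$
As $f_J(A)\ge1$, such pairs have total $f_J$-weight at least $1/(8m^2)$.

Apply (2) to the insertion of such a pair together with an independent $h$-tuple from $D\cap N(v,v')$. In the resulting configuration, $v$ and $v'$ are the only particles in $A$, and $N(v,v')$ contains at most $9m^3$ particles. Hence
$$2(9m^3)^h\ge\mathbb P(\mathcal J'')\,\frac{e^{-2\beta}}{8m^2}\Big(\frac{e^{-4\beta}F}{4m^2h^r}\Big)^h.$$

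Now $e^\beta\le m$, $F\ge(m-1)^\Lambda\ge m^{18r}$ and $36m^9h^r\le m^{6r}$. Therefore
$$\mathbb P(\mathcal J_m)\le32m^4\Big(\frac{36m^9h^r}F\Big)^h\le32m^4m^{-72rm}\le m^{-3\Lambda m}.$$
Substituting into (3) completes the proof. ∎

Fix an edge $xy$. The distribution proportional to $\mathbb P(I)f_I(x)f_I(y)$ is our model with activities $\lambda_ze^{-\beta_{xz}-\beta_{yz}}$. Let $X_I(x,y)$ be the variable $X_I(N(x,y))$ computed with those activities. Then
$$f_{I-B}(N(x,y))\le e^{4\beta}\big(|B|+X_I(x,y)\big)^\Lambda\qquad\text{for all }B\subseteq I.\tag{4}$$
Lemma 3.1, followed by (2) and (1), gives
$$\langle\mathbf 1_{x\sim y}X_I(x,y)\rangle\le\langle\mathbf 1_{x\sim y}I(N(x,y))\rangle+2e^\beta M\le T+2e^\beta M.\tag{5}$$

Call an edge $xy$ *$S$-tame* in $I$ if $\kappa_I(x,y)\le S$ and $X_I(x,y)\le S$. Adding particles preserves tameness. Let $b_S(I,x,y,v)$ be the number of particles $z$ of $I$ with $z\sim v$ and $\kappa_I(x,y,z)\ge1/S$.

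**Lemma 3.2.** *Let $S\ge e^{10\beta}$ and $1\le j\le\Lambda\log S$. Suppose that $a(I,x,y,v)\in[0,S]$ vanishes unless $xyv$ is a triangle and $xy$ is $S$-tame. Then*
$$\langle a\,b_S^{\,j}\rangle\le(6\Lambda\log S)^j\big(\langle a\rangle+M\big).$$

*Proof.* Fix $I$ and an $S$-tame edge $xy$. Let $B$ consist of the particles $z$ with $\kappa(x,y,z)\ge1/S$. By (4),
$$W:=\sum_{v\in N(x,y)}f_I(v)e^{b_S(I,x,y,v)}\le f_{I-B}(N(x,y))\le S(|B|+S)^\Lambda.$$
If $B$ is nonempty, then $1/S\le\kappa(x,y)\le S$, and Jensen's inequality gives $W\ge S^{-1}e^{|B|/S^2}$. If $|B|>S^3$, these bounds imply $|B|^{1/3}\le3\Lambda\log|B|$, which is impossible since $S\ge e^{10\beta}$. Thus $|B|\le S^3$ and $W\le S^{5\Lambda}$.

Put $m=6\Lambda\log S\ge j$. As $b^je^{-b}$ decreases for $b\ge j$, we have $b^j\le m^j(1+e^{b-m})$ for all $b\ge0$. Since $SWe^{-m}\le1$,
$$\sum_vf_I(v)\,a\,b_S^{\,j}\le m^j\Big(\sum_vf_I(v)\,a+1\Big).$$
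Integrate this against the mass of $(I,x,y)$. ∎

## 4. Fans

A *fan* $(v;u_0,u_1,u_2,u_3)$ is a vertex $v$ together with a walk $u_0u_1u_2u_3$ inside $N(v)$. Let $\pi$ be the measure on configurations and fans with density
$$\frac1{\kappa(v,u_1)\,\kappa(v,u_2)}.$$
For $i=0,1,2$, the marginal of $(I,v,u_i,u_{i+1})$ is the mass on ordered triangles. Consequently, for each of the seven edges of the fan, the marginal of $I$ and that edge has density $\kappa(x,y)\mathbf 1_{x\sim y}$.

Call a fan *$S$-good* in $I$ if
$$u_0u_1\text{ is }S\text{-tame},\qquad 1/S\le\kappa(v,u_1)\le S,\qquad \kappa(u_0,u_1,u_3)\ge1/S.$$

**Lemma 4.1.** *We have $T\le e^{70\beta}M$. For all $S\ge e^{50\beta}$,*
$$\pi(\text{not }S\text{-good})\le e^{70\beta}S^{-1/6}M.$$

*Proof.* Put $M'=M+T$. For an edge $xy$ and $y'\in N(x)$, define
$$p(x;y,y')=\sum_{w\in N(x,y,y')}\frac{f_I(w)}{\kappa(x,y)\,\kappa(x,w)}.$$
This is the two-step kernel of the weighted random walk in $N(x)$, so
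$$\sum_{y'\in N(x)}f_I(y')\,p(x;y,y')\le1.\tag{6}$$
On a fan, put
$$p_0=p(v;u_1,u_3),\qquad p_1=p(u_1;u_0,u_2),\qquad p_2=p(u_2;u_1,u_3).$$
These have the same distribution under $\pi$. Indeed, let $(x,w,y,y')$ be any of $(v,u_2,u_1,u_3)$, $(u_1,v,u_0,u_2)$ and $(u_2,v,u_1,u_3)$. In each case its marginal has density $1/\kappa(x,w)$ on the set where $x\sim w$ and $y,y'\in N(x,w)$.

Let $\phi(R)=\pi(p_0<1/R)$.

*Step 1.* We claim that for $R\ge e^{10\beta}$,
$$\pi(\text{not }R^5\text{-good})\le4\phi(R)+4M'/R.\tag{7}$$
We discard four sets of fans.

1. By (6), $\int p_0\,\kappa(v,u_2)\,d\pi\le T$, so $\pi(\kappa(v,u_2)>R^2)\le\phi(R)+T/R$. The same bound holds for every edge of the fan. Discard the fans with $\kappa(u_0,u_1)>R^2$ or $\kappa(v,u_1)>R^2$.
2. Discard those with $\kappa(v,u_1)<1/R$ or $\kappa(v,u_2)<1/R$. Their measure is at most $2M/R$.
3. Discard those with $\kappa(u_0,u_1)\le R^2$ and $X_I(u_0,u_1)>R^5$. By (5), their measure is at most $2e^\beta M'/R^3\le M'/R$.
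4. Summing first over $v$, and then using (6) for $u_3$ and for $u_2$, gives
$$\int\frac{p_1p_2\,\kappa(v,u_1)\,\kappa(v,u_2)}{\kappa(u_0,u_1,u_2,u_3)}\,d\pi\le M.$$
Discard the fans where this integrand exceeds $R$, or where $\min(p_1,p_2)<1/R$. Their measure is at most $M/R+2\phi(R)$.

Every remaining fan has $\kappa(u_0,u_1,u_2,u_3)\ge R^{-5}$ and is $R^5$-good. This proves (7).

*Step 2.* The marginal of $(I,v,u_0,u_1,u_3)$ has density $p_0$. So for $S\ge e^{10\beta}$, the quantity $R\,\pi(S\text{-good},\ p_0<1/R)$ is at most the mass of the tuples for which

- $vu_0u_1$ is a triangle and $u_0u_1$ is $S$-tame;
- $u_3\sim v$ and $\kappa(u_0,u_1,u_3)\ge1/S$.

Use (2) to insert $u_3$ as a particle. By (1), the other three vertex weights lose a factor of at most $e^{6\beta}$ in total. The edge stays tame, and $\kappa(u_0,u_1,u_3)$ stays at least $S^{-2}$. Thus the inserted particle is counted by $b_{S^2}$. Lemma 3.2, with $j=1$ and $a$ an indicator, gives
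$$\pi(S\text{-good},\ p_0<1/R)\le12\Lambda e^{6\beta}(\log S)\,M'/R.$$

*Step 3.* Take $S=(10R)^5$ and apply (7) at $10R$. For $R\ge e^{10\beta}$, we get
$$\phi(R)\le4\phi(10R)+e^{7\beta}M'\,\frac{\log R}R.$$
The marginal in Step 2 also shows that $\phi(R)\le T\lambda(\Gamma)/R$, so $4^i\phi(10^iR)\to0$. Iterating therefore yields $\phi(R)\le2e^{7\beta}M'(\log R)/R$. By (7),
$$\pi(\text{not }S\text{-good})\le e^{8\beta}S^{-1/6}M'\qquad(S\ge e^{50\beta}).$$
The $S$-good fans have measure at most $SM$, and $\pi$ has total measure $T$. Taking $S=e^{60\beta}$ gives $T\le e^{60\beta}M+e^{-2\beta}M'$. Hence $M'\le e^{61\beta}M$, and both assertions follow. ∎

## 5. Large and small codegrees

Let $\Gamma_1\subseteq\Gamma$ be a vertex set inside which every edge has coupling exactly $\beta$. Put
$$\kappa_1(v,u)=f_I(N(v,u)\cap\Gamma_1),\qquad K=\exp\big(\beta+600\sqrt{q\beta}\big).$$
Lemma 4.1 bounds typical codegrees by $e^{O(\beta)}$. We need the coefficient of $\beta$ to be close to $1$.

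**Proposition 5.1.** *The triples $(I,v,u)$ with $v\in\Gamma_1$, $u\sim v$ and $\kappa_1(v,u)\ge K$ have mass at most $e^{-2\beta}M$.*

*Proof.* Suppose not. We count stars with independent leaves in two ways. Set
$$j=\lceil\sqrt{\beta/q}\,\rceil,\qquad R=e^{500\beta},\qquad S=e^{4000j\beta}.$$
Discard the triples with $\kappa(v,u)>R$, whose mass is at most $T/R$. The remaining triples have mass at least $e^{-3\beta}M$.

Extend each remaining triple by sampling $z_0,\dots,z_j$ independently from $N(v,u)\cap\Gamma_1$, with probabilities proportional to $f_I$. This gives a measure $\sigma$ on tuples $(I,v,u,z_0,\dots,z_j)$, with density at most $K^{-j}$. Consider three conditions.

(i) The tuple $(z_0,\dots,z_j)$ is independent.

(ii) $\kappa(v,z_0)\le R$.

(iii) If $y\in N(v,z_0)$ is sampled proportionally to $f_I$, then with probability at least $1-\frac12e^{-2j\beta}$, all the fans $(v;y,z_0,u,z_i)$ with $1\le i\le j$ are $S$-good.

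By Lemma 2.1, (i) has conditional probability at least $r^{-(j+1)^2}\ge e^{-2\beta}$. So it holds on a set of $\sigma$-measure at least $e^{-5\beta}M$.

The marginal of the triangle $(I,v,z_0,u)$ has density at most $1$. So (ii) fails on measure at most $\pi(\text{not }R\text{-good})\le e^{-7\beta}M$.

After $y$ is sampled, the marginal of each fan in (iii) has density
$$\frac1{\kappa_1(v,u)^2\,\kappa(v,z_0)}\le\frac R{\kappa(v,u)\,\kappa(v,z_0)}$$
on its support. It is therefore dominated by $R\pi$. By Lemma 4.1 and Markov's inequality, (iii) fails on measure at most
$$2e^{2j\beta}\,jR\,e^{70\beta}S^{-1/6}M\le e^{-7\beta}M.$$

Hence all three conditions hold on measure at least $e^{-6\beta}M$. Call $(I,v,z_0,\dots,z_j)$ *admissible* if some $u$ extends it to a tuple in the support of $\sigma$ satisfying (i)–(iii). By (ii), the possible $u$ have total weight at most $R$. Thus
$$e^{-6\beta}M\le RK^{-j}\langle\mathbf 1_{\rm admissible}\rangle.\tag{8}$$

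For an admissible tuple, put $I'=I+z_1+\dots+z_j$. The leaves are independent and the whole star lies in $\Gamma_1$. So
$$f_{I'}(v)=e^{-j\beta}f_I(v),\qquad f_{I'}(z_0)=f_I(z_0).$$
Let $Q(I',v,z_0)$ count the ordered $j$-tuples $\mathbf z$ of distinct particles of $I'$ for which $(I'-\mathbf z,v,z_0,\mathbf z)$ is admissible. By (2),
$$\langle\mathbf 1_{\rm admissible}\rangle=e^{j\beta}\langle Q\rangle.\tag{9}$$

Fix a tuple counted by $Q$, and sample $y\in N(v,z_0)$ proportionally to $f_{I'}$. We have $e^{-2j\beta}f_I\le f_{I'}\le f_I$. So by (iii), with probability at least $1/2$, all $j$ fans are $S$-good in $I$. In that event $yz_0$ is $S^2$-tame in $I'$, and
$$\kappa_{I'}(v,z_0)\ge S^{-2},\qquad \kappa_{I'}(y,z_0,z_i)\ge S^{-2}\quad(1\le i\le j).$$
In particular, each of $z_1,\dots,z_j$ is counted by $b_{S^2}(I',y,z_0,v)$.

Define $a(I',y,z_0,v)=1/\kappa_{I'}(v,z_0)$ if $yz_0v$ is a triangle, $yz_0$ is $S^2$-tame in $I'$, and $\kappa_{I'}(v,z_0)\ge S^{-2}$. Otherwise put $a=0$. Then $a\le S^2$ and $\langle a\rangle\le M$, and we have shown that
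$$Q(I',v,z_0)\le2\sum_yf_{I'}(y)\,a(I',y,z_0,v)\,b_{S^2}(I',y,z_0,v)^j.$$
Lemma 3.2 gives $\langle Q\rangle\le4(12\Lambda\log S)^jM$. Together with (8) and (9), this yields
$$\log K\le\beta+\frac{507\beta}j+\log(12\Lambda\log S)\le\beta+510\sqrt{q\beta},$$
a contradiction. ∎

Edges of small codegree are controlled by a Shearer-type argument.

**Lemma 5.2.** *Let $u\in\Gamma$ have $\lambda_u\le1$, and put $U_I=\{v\in N(u)\cap\Gamma_1:\kappa_1(v,u)<K\}$. For every $\ell\ge1$,*
$$\mathbb E[f_I(u)f_I(U_I)]\le28K\big(\ell\,\mathbb Ef_I(u)+e^{-\ell}\big).$$

*Proof.* For an integer $h\ge1$, let $\mathcal E_h$ be the event $f_I(U_I)\ge7Kh$. Each vertex of $U_I$ has neighbours of total weight less than $K$ in $U_I$. So on $\mathcal E_h$, choosing entries one at a time shows that the independent tuples in $U_I^h$ have total weight at least $(6h)^h$.

If also $I(N(u))<h$, then inserting such a tuple leaves fewer than $2h$ particles in $N(u)$. By (2),
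$$\mathbb P(\mathcal E_h,\ I(N(u))<h)\le(2h)^h/(6h)^h\le e^{-h}.$$
If $I(N(u))\ge h$, then $f_I(u)\le e^{-h}$. Hence $\mathbb E[f_I(u)\mathbf 1_{\mathcal E_h}]\le2e^{-h}$. The lemma follows from
$$f_I(U_I)\le7K\Big(\lceil\ell\rceil+\sum_{h\ge\lceil\ell\rceil}\mathbf 1_{\mathcal E_h}\Big).\qquad∎$$

## 6. Proof of the lower bound

Let $G$ be as in Theorem 1.1, and put $\ell=\log d$. Write $Z(\lambda,\beta)$ for the partition function of the model on $G$ with all activities $\lambda$ and all couplings $\beta$.

We need one more estimate. In any model with activities at most $1$, let $U$ be a nonempty vertex set and $\nu=\mathbb EI(U)$. Then $\mathbb P(I)f_I(x)/\nu$ is a probability distribution on pairs $(I,x)$ with $x\in U$. Under it, $e^{H_I(x)}$ has mean at most $|U|/\nu$. Jensen's inequality gives
$$\mathbb E\sum_{x\in U}f_I(x)H_I(x)\le\nu\log(|U|/\nu).\tag{10}$$

**Proposition 6.1.** *Let $C_0q\le\beta\le\ell$ and $\varepsilon=1200\sqrt{q/\beta}$. If $0<\lambda\le d^{-4\varepsilon}$, then*
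$$\log Z(\lambda d^{4\varepsilon},2\beta)\ge\log Z(\lambda,\beta)-2n\ell/d.$$

*Proof.* Since $C_0$ is large, $\beta^{-1/2}\le\varepsilon\le1$. Let $\Gamma$ have vertex set $\Gamma_1\cup\Gamma_2$, where $\Gamma_i=V(G)\times\{i\}$. Join $(v,i)$ to $(u,i')$ whenever $vu\in E(G)$. This graph is $K_r$-free.

Use coupling $\beta$ inside $\Gamma_1$, coupling $2\beta$ inside $\Gamma_2$, and coupling $(1+\varepsilon)\beta$ between them. Give the vertices of $\Gamma_i$ activity $\lambda_i$, where $d^{3\varepsilon}\lambda_1\le\lambda_2\le1$. Put $\nu_i=\mathbb EI(\Gamma_i)$ and $\nu=\nu_1+\nu_2$. We claim that
$$\nu_1\le\varepsilon\nu_2+n/d.\tag{11}$$

Suppose not. Then $\nu_1\ge n/d$ and $\nu\le2\nu_1/\varepsilon$. By (2) and (10),
$$\beta e^{-2\beta}M\le\mathbb E\sum_xf_I(x)H_I(x)\le\nu\log(2d)\le2\ell\nu.$$
So $e^{-2\beta}M\le\ell\nu$. By Proposition 5.1 and Lemma 5.2, the mass $M_{12}$ of edges in $\Gamma_1\times\Gamma_2$ satisfies
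$$M_{12}\le\ell\nu+28K(\ell\nu_2+n/d)\le57K\ell\nu,$$
where $K=e^{\beta+\varepsilon\beta/2}$.

Let $\mathbb E_1$ denote expectation over $(I,v)$ with probabilities $\mathbb P(I)f_I(v,1)/\nu_1$. Let $m_i$ be the number of particles in $\Gamma_i$ adjacent to $(v,1)$. By (2),
$$\mathbb E_1m_2=\frac{e^{-(1+\varepsilon)\beta}M_{12}}{\nu_1}\le\frac{114}\varepsilon e^{-\varepsilon\beta/2}\ell\le\frac{\varepsilon\ell}\beta.$$
The last step uses $\varepsilon\ge\beta^{-1/2}$ and the fact that $\beta$ is large. Also $\mathbb E_1H_I(v,1)\le\ell$ by (10). Therefore
$$H_I(v,2)-H_I(v,1)=\varepsilon\beta m_1+(1-\varepsilon)\beta m_2\le\varepsilon H_I(v,1)+\beta m_2$$
has $\mathbb E_1$-mean at most $2\varepsilon\ell$. By Jensen's inequality,
$$\frac{\nu_2}{\nu_1}=\frac{\lambda_2}{\lambda_1}\,\mathbb E_1e^{H_I(v,1)-H_I(v,2)}\ge d^\varepsilon\ge e^{\varepsilon\beta}>\frac1\varepsilon.$$
This contradicts $\nu_1>\varepsilon\nu_2$, and proves (11).

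Now take $\lambda_1=\lambda d^{-t}$ and $\lambda_2=\lambda d^{(3+t)\varepsilon}$ for $0\le t\le1$. Let $\widetilde Z(t)$ be the partition function on $\Gamma$. By (11),
$$(\log\widetilde Z)'(t)=\ell(\varepsilon\nu_2-\nu_1)\ge-n\ell/d.$$
Keeping only the configurations on $\Gamma_1$ gives $\widetilde Z(0)\ge Z(\lambda,\beta)$. Dropping all couplings that involve $\Gamma_1$ gives $\widetilde Z(1)\le e^{n/d}Z(\lambda d^{4\varepsilon},2\beta)$. The proposition follows. ∎

**Proof of the lower bound in Theorem 1.1.** Put $\beta_i=2^iC_1q$ and $\varepsilon_i=1200\sqrt{q/\beta_i}$. Choose the absolute constant $C_1\ge C_0$ so that $\sum_{i\ge0}4\varepsilon_i\le1/2$. Let $L=\ell/\beta_0$. If $L$ is below any fixed constant, Turán's bound suffices. So assume that $L$ is large.

Compare the model with independent Poisson multiplicities of mean $x=L/(4d)$. Jensen's inequality gives
$$\log Z(d^{-1/2},\beta_0)\ge nx\log\frac{d^{-1/2}}x-\beta_0x^2\frac{nd}2\ge nx\Big(\frac\ell4-\frac\ell8\Big)=\frac{nL\ell}{32d}.$$
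Apply Proposition 6.1 a total of $k=\lceil\log_2L\rceil$ times. The activity stays at most $1$, and $\beta_k\ge\ell$. As $Z$ increases with $\lambda$,
$$\log Z(1,\beta_k)\ge\frac{n\ell}d\Big(\frac L{32}-2k\Big).$$

Let $I$ be drawn from the model on $G$ with activity $1$ and coupling $\beta_k$, and put $\nu=\mathbb E|I|$. The function $\log Z$ is convex in $\log\lambda$, with derivative $\nu$ at $\lambda=1$. Also $\log Z(1/d,\beta_k)\le n/d$. Hence
$$\nu\ge\frac{\log Z(1,\beta_k)-n/d}\ell\ge\frac{nL}{64d}\ge\frac nd.$$

By (2) and (10), the expected number of ordered pairs of adjacent particles is at most $\nu\ell/\beta_k\le\nu$. By (2), the expected number of ordered pairs of distinct particles at the same vertex is $\mathbb E\sum_vf_I(v)^2\le\nu$. So on average there are at most $\nu$ unordered pairs of these two kinds.

Keep each particle independently with probability $1/2$, and delete one particle from each such pair that survives. What remains is an independent set of $G$, of expected size at least $\nu/4$. Thus
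$$\alpha(G)\ge\frac{nL}{256d}=\frac1{256C_1}\cdot\frac nd\cdot\frac{\log d}{\log r}.\qquad∎$$

## 7. Sharpness and the corollaries

**Sharpness in Theorem 1.1.** Let $3\le r\le d$, and put
$$D=\Big\lceil\frac{2\log(ed)}{\log(r-1)}\Big\rceil=O\Big(\frac{\log d}{\log r}\Big),\qquad m=\lfloor d/D\rfloor.$$
We construct a $K_r$-free graph of maximum degree at most $d$ with $\alpha\le4nD/d$. If $m\le1$, an edgeless graph will do.

Otherwise take the vertex set $[m]^D$, so that $n=m^D$. Independently for each axis-parallel line, colour its points independently and uniformly with $r-1$ colours. Join two points of the line if their colours differ. Every clique lies in a line, so the graph is $K_r$-free. Its maximum degree is at most $Dm\le d$.

There are $Dn/m$ lines, and each vertex lies on $D$ of them. So a fixed set of $k=2n/m$ vertices is independent with probability at most
$$(r-1)^{-(Dk-Dn/m)}=(r-1)^{-Dk/2}\le(ed)^{-k}.$$
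There are at most $(em/2)^k<(ed)^k$ such sets. Hence some outcome has $\alpha<2n/m\le4nD/d$. ∎

**Proof of Corollary 1.2.** Take $C\ge\max(4,4/c)$, with $c$ from Theorem 1.1. If $k\le s^4$, the claim follows from the Erdős–Szekeres bound. Otherwise define
$$U_i=\Big(\frac{C\log s}{\log k}\Big)^{i-2}\frac{k^{i-1}}{(i-1)!}\qquad(2\le i\le s).$$
Then $U_2=k=R(2,k)$ and $U_i/U_{i-1}\ge\sqrt k$. So $\log U_i\ge\frac i2\log k$.

Suppose that $R(i-1,k)\le U_{i-1}$. A $K_i$-free graph on $n$ vertices with $\alpha<k$ then has maximum degree at most $U_{i-1}$. Theorem 1.1 gives
$$n\le\frac{kU_{i-1}\log s}{c\log U_{i-1}}\le\frac{2k\log s}{c\,(i-1)\log k}\,U_{i-1}\le\frac{U_i}2.$$
Thus $R(i,k)\le U_i$. By induction $R(s,k)\le U_s$, and $k^{s-1}/(s-1)!\le\binom{k+s-2}{s-1}$. ∎

**Proof of Corollary 1.3.** We may assume that $d$ is large. The argument in [11, Section 4] shows that a graph of minimum degree at least $d$ has one of the following:

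- a triangle-free induced subgraph of minimum degree at least $d^{1/6}$;
- an induced subgraph with at most $d$ vertices and at least $d^{7/6}$ edges.

A triangle-free graph of minimum degree $\delta$ has an induced bipartite subgraph of minimum degree $\Omega(\log\delta)$, by [12] together with [8, Theorem 3.1]. This settles the first case.

In the second case we use a regularisation in the style of Erdős and Simonovits. Choose an induced subgraph $H$ maximising $e(H)/|H|^{13/12}$. Let it have $h$ vertices and average degree $D$. Then $D\ge d^{1/12}$, and every induced subgraph of $H$ has average degree at most $D$.

Let $t$ be a large absolute integer, and split $V(H)$ into $t$ parts of size at most $2h/t$. Given a set $W$ of at most $h/t$ vertices, apply maximality to the union of $W$ with each part. This shows that $W$ meets at most $t(3/t)^{13/12}e(H)\le e(H)/2$ edges.

By Theorem 1.1, we can successively remove independent sets $V_1,\dots,V_k$ from $H$, with $k=O(D\log r/\log D)$, until at most $h/t$ vertices remain. Their union spans at least $Dh/4$ edges, while $\sum_{i<j}|V_i\cup V_j|\le kh$. So some $V_i\cup V_j$ spans at least $\frac D{4k}|V_i\cup V_j|$ edges. It contains an induced bipartite subgraph of minimum degree at least $D/(4k)=\Omega(\log d/\log r)$. ∎

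**Proof of Corollary 1.4.** We follow the deduction in [4]. Recall that $\vartheta(G)$ is the maximum of $\sum_vx_v$, where $x_v=\|\mathbf u_v\|^2=\mathbf u_v\cdot\mathbf u_0$ for a unit vector $\mathbf u_0$, and adjacent vertices have orthogonal vectors. The values $x_v$ sum to at most $1$ on every clique.

Halperin's theorem [10], as stated in [4, Section 2], says that for $0\le\eta\le1/2$,
$$|\{v:x_v\ge\eta\}|=O\big(\alpha(G)\,d^{1-2\eta}\sqrt{\log d}\big).$$
Take an optimal solution and $\eta=2\log\log d/\log d$. The vertices with $x_v\ge\eta$ contribute $O(\alpha(G)d/\log^2d)$. So do those with $x_v\le\log^{-2}d$, since $n\le(d+1)\alpha(G)$.

The remaining vertices induce a $K_r$-free graph with $r=\lceil\log^2d\rceil$. By Theorem 1.1, there are $O(\eta d\,\alpha(G))$ of them. Each contributes at most $\eta$, so $\vartheta(G)=O(\eta^2d\,\alpha(G))$. ∎

Our proof does not give an efficient algorithm. It also leaves open whether $\chi(G)=O(\Delta\log r/\log\Delta)$ for $K_r$-free graphs of maximum degree $\Delta$.
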